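\documentclass[11pt,letterpaper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=30mm]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Sv}{\mathcal{S}_v}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\reg}{\textup{\textsf{reg}}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\floor}[1]{\lfloor #1\rfloor}
\newcommand{\ceil}[1]{\lceil #1\rceil}

\title{\MakeUppercase{The Maximum Number of Regular Triangulations of a Point Set}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A triangulation of a point set in $\R^d$ is \emph{regular} if it is the projection of the lower convex hull of some lifting of the points to $\R^{d+1}$. For fixed $d\geq3$, the maximum number of regular triangulations of $n$ points was known to lie between $(n!)^{\floor{(d-1)/2}-o(1)}$ and $(n!)^{d+1+o(1)}$. We prove that the lower exponent, due to Padrol, Philippe and Santos, is the correct one in every dimension. This follows from a bound for individual point sets: if no regular triangulation has more than $\mu n$ simplices, where $\mu\geq2$, then there are at most $(c\mu\log^{c}\mu)^n$ regular triangulations, where $c$ depends only on $d$. In particular, a point set whose regular triangulations all have linear size has at most exponentially many of them. We also prove that a lattice $d$-polytope of volume $V$ has $2^{\Oh(V)}$ lattice triangulations, regular or not.
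\end{abstract}

\section{Introduction}

This paper determines, on a logarithmic scale, how many regular triangulations a set of $n$ points in $\R^d$ can have\footnote{The dimension is fixed throughout, and constants, including those hidden by asymptotic notation, depend on the dimension only. We write $[n]:=\{1,\dots,n\}$ and $\log:=\log_2$. See \cite{DRS} for background on triangulations.}. Let $A=\{p_1,\dots,p_n\}$ affinely span $\R^d$. No general position is assumed. Give each point $p_i$ a generic \emph{height} $w_i$, and consider the convex hull of the points $(p_i,w_i)\in\R^{d+1}$. Its lower facets project to a triangulation $T(w)$ of the convex hull of $A$, which need not use every point. A triangulation obtained in this way is \emph{regular}. We identify a triangulation with its set of $d$-simplices, and its \emph{size} is the number of these simplices.

Let $\reg(A)$ be the number of regular triangulations of $A$. Let $\reg_d(n)$ be the maximum of $\reg(A)$ over all $n$-point sets $A$ spanning $\R^d$.

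\subsection{Background and Motivation}

Gelfand, Kapranov and Zelevinsky \cite{GKZ} showed that the regular triangulations of $A$ are the vertices of a polytope, the \emph{secondary polytope} of $A$. Thus $\reg_d(n)$ is the maximum number of vertices of a secondary polytope. The complexity of these polytopes has been studied since the work of Billera, Filliman and Sturmfels \cite{BFS}.

In the plane the answer is at most exponential. Ajtai, Chv\'atal, Newborn and Szemer\'edi \cite{ACNS} proved that $n$ points have $2^{\Oh(n)}$ triangulations of any kind, and Sharir and Sheffer \cite{SS} reduced the base to $30$.

Higher dimensions behave differently. De Loera, Rambau and Santos \cite[Theorem 7.2.10]{DRS} described $4$-dimensional point sets with $(n!)^{1/2-o(1)}$ regular triangulations. Padrol, Philippe and Santos \cite{PPS} then found realisations of the cyclic $d$-polytope with at least $\prod_{j=d}^{n-1}\binom{j-d+k}{k}$ regular triangulations, where $k=\floor{(d-1)/2}$. For an upper bound, observe that $T(w)$ changes only when $d+2$ lifted points pass through a common non-vertical hyperplane. So $\reg(A)$ is at most the number of cells cut out by $\binom{n}{d+2}$ hyperplanes in $\R^n$; see \cite{BFS,DRS}. These are the best bounds known to us.

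\begin{lem}[\cite{PPS,BFS,DRS}]\label{lem:known}
For $d\geq3$,
$$n^{\floor{(d-1)/2}n}\,2^{-\Oh(n)}\leq\reg_d(n)\leq n^{(d+1)n}\,2^{\Oh(n)}.$$
\end{lem}

For example, the exponent of $n!$ in $\reg_3(n)$ was only known to lie between $1$ and $4$. The extremal problem for the size of a single triangulation is settled by McMullen's Upper Bound Theorem.

\begin{lem}[\cite{McMullen}]\label{lem:ubt}
A $D$-polytope with at most $n$ facets has $\Oh(n^{\floor{D/2}})$ vertices, and dually. Hence a regular triangulation of $n$ points in $\R^d$ has size $\Oh(n^{\ceil{d/2}})$.
\end{lem}

More is known when $A$ is the set of lattice points of a lattice polytope of normalised volume $V$. Then the vertices of the secondary polytope are non-negative integer vectors with coordinate sum $(d+1)V$. Hence
\begin{equation}\label{eq:gkz}
\reg(A)\leq\binom{(d+1)V+n-1}{n-1}\leq 2^{\Oh(V)};
\end{equation}
see \cite{DMR} for an application. This argument needs both integrality and regularity. Non-regular lattice triangulations have been counted in the plane by Orevkov \cite{Orevkov}, Anclin \cite{Anclin}, and Kaibel and Ziegler \cite{KZ}. For $d\geq3$ we know of no earlier general bound on their number that improves on the trivial $2^{\Oh(V\log V)}$.

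\subsection{Our Results}

Our main result closes the gap between the exponents in Lemma~\ref{lem:known}. For every $d\geq3$ we prove that
$$\reg_d(n)=(n!)^{\floor{(d-1)/2}+o(1)}$$
(Theorem~\ref{thm:main}). The upper bound is a special case of a bound for individual point sets. If every regular triangulation of $A$ has size at most $\mu n$, where $\mu\geq2$, then
$$\reg(A)\leq\big(c\,\mu\log^{4d+8}\mu\big)^n$$
(Theorem~\ref{thm:size}). Up to the logarithmic factor, this extends \eqref{eq:gkz} from lattice points to arbitrary point sets. For bounded $\mu$ it gives an exponential bound, as in the plane.

Both statements are deduced in Section~\ref{sec:regular} from a theorem about polytopes with prescribed facet normals (Section~\ref{sec:normals}). Then we prove that the bound $2^{\Oh(V)}$ holds for all lattice triangulations, in every dimension (Section~\ref{sec:lattice}). Section~\ref{sec:open} lists some questions that remain.

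Our starting point is the method by which Carmi, Dujmovi\'c, Morin and Wood \cite{CDMW} count graphs that can be drawn with few edge-lengths; see also Bar\'at, Matou\v{s}ek and Wood \cite{BMW}. They sort the drawings by the zero-pattern of a family of polynomials. All graphs with a given pattern lie in one host graph, and an extremal theorem says that the host is sparse. We use the same two ingredients, but alternate them. A sign pattern in a few of the variables yields a sparse host, and the host tells us which polynomials to examine next. In the end only about $\mu n$ polynomials matter, rather than $n^{d+2}$.

\subsection{Relatives with Moving Points}

A different problem is to count the complexes that can be realised on \emph{some} point set. Goodman and Pollack \cite{GP} and Alon \cite{Alon} used sign patterns to bound the number of labelled $d$-polytopes with $n$ vertices by $(n!)^{d^2+o(1)}$. Benedetti and Ziegler \cite{BZ} and Adiprasito and Benedetti \cite{AB} proved that several classes of triangulations have only exponentially many isomorphism types, in terms of their size. Such results do not control the number of ways in which one abstract complex can be placed on a given point set, which may a priori be as large as $n!$.

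\section{Polytopes with Prescribed Normals}\label{sec:normals}

This section bounds the number of combinatorial types that a polytope takes as its facets are translated.

Fix $D\geq2$ and vectors $a_1,\dots,a_n\in\R^D$. Assume that $O\subseteq[n]$ is a set of $D+1$ indices whose vectors positively span $\R^D$. For $w\in\R^n$ and $R\subseteq[n]$, let
$$P_w(R):=\{x\in\R^D:\ip{a_i}{x}\leq w_i\text{ for all }i\in R\}.$$
Call $w$ \emph{generic} if, for every $x\in\R^D$, the vectors $a_i$ with $\ip{a_i}{x}=w_i$ are linearly independent. This excludes only finitely many hyperplanes in $\R^n$.

A \emph{basis} is a set $B$ of $D$ indices whose vectors are linearly independent. Let $x_B$ be the solution of $\ip{a_i}{x}=w_i$, $i\in B$. Its coordinates are linear forms in the variables $w_i$, $i\in B$. An index $i$ \emph{conflicts} with $B$ if $\ip{a_i}{x_B}\geq w_i$. Let
$$\B_w(R):=\{B\subseteq R: B\text{ is a basis and }x_B\in P_w(R)\}.$$
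If $w$ is generic, $O\subseteq R$ and $P_w(R)\neq\emptyset$, then $P_w(R)$ is a simple $D$-polytope, and $B\mapsto x_B$ is a bijection from $\B_w(R)$ to its vertices.

Fix $\mu\geq2$. Let $W$ be the set of generic $w\in\R^n$ such that $P_w([n])\neq\emptyset$ and
\begin{equation}\label{eq:hyp}
|\B_w(R)|\leq\mu n\quad\text{whenever }O\subseteq R\subseteq[n].
\end{equation}
Our aim is to bound the number of distinct sets $\B_w([n])$ with $w\in W$.

The \emph{sign pattern} of a sequence of real polynomials at a point is the sequence of signs, in $\{-,0,+\}$, of their values. We use the following form of Warren's theorem, due to Pollack and Roy; see \cite[Theorem 6.2.1]{Matousek}.

\begin{lem}[\cite{Warren,PR}]\label{lem:signs}
A sequence of $t$ real polynomials of degree at most $\delta$ in $p\geq2$ variables has at most $(50\,\delta(t+p)/p)^p$ sign patterns.
\end{lem}

We also use that, for real $s\geq0$ and $K\geq1$,
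\begin{equation}\label{eq:binom}
\sum_{j\leq s}\binom{n}{j}\leq K^s\Big(1+\frac1K\Big)^n\leq K^s\e^{n/K}.
\end{equation}

\subsection{Small samples}

We first show that a few of the inequalities approximate the whole system. The proof is the sampling argument of Clarkson and Shor \cite{CS}, followed by an alteration. Related nets appear in the work of Varadarajan \cite{Varadarajan}. Let $\gamma:=3D+4$.

\begin{lem}\label{lem:net}
Let $w\in W$ and $K\geq\max\{2,\log\mu\}$. There is a set $S\subseteq[n]$ with $|S|\leq2n/K$ such that, for every $R\supseteq O\cup S$, every $B\in\B_w(R)$ conflicts with at most $\gamma K^2$ indices.
\end{lem}

\begin{proof}
Let $\mathcal A$ be the set of bases $B$ with $x_B\in P_w(O)$. For $B\in\mathcal A$, let $U_B:=\{i:\ip{a_i}{x_B}>w_i\}$. This set is disjoint from $O\cup B$. Since $w$ is generic, the indices that conflict with $B$ are those in $B\cup U_B$.

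Let $q:=1/(2K)$, and put each index in a random set $Q$ independently with probability $q$. Then $B\in\B_w(O\cup Q)$ with probability at least $q^D(1-q)^{|U_B|}$. By \eqref{eq:hyp},
$$\sum_{B\in\mathcal A}(1-q)^{|U_B|}\leq\mu n(2K)^D.$$

Let $h:=2K\ln(\mu(2K)^{D+1})$. Now put each index in a random set $S_0$ independently with probability $2q$. Say that $B\in\mathcal A$ is \emph{missed} if $|U_B|>h$ and $U_B\cap S_0=\emptyset$. Since $1-2q\leq(1-q)^2$, the expected number of missed bases is at most
$$\e^{-qh}\sum_{B\in\mathcal A}(1-q)^{|U_B|}\leq\frac{n}{2K}.$$
Obtain $S$ from $S_0$ by adding one element of $U_B$ for each missed $B$. The expected size of $S$ is less than $2n/K$. Fix an outcome with $|S|\leq2n/K$.

If $R\supseteq O\cup S$ and $B\in\B_w(R)$, then $B\in\mathcal A$ and $U_B\cap S=\emptyset$. Thus $|U_B|\leq h$. Since $\ln\mu\leq K$ and $\ln(2K)\leq K$, we have $h+D\leq2(D+2)K^2+D\leq\gamma K^2$.
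\end{proof}

\subsection{Charts}

The following objects play the role of host graphs. A \emph{chart} is a triple $(R,\B,L)$, where $O\subseteq R\subseteq[n]$, $\B$ is a set of bases contained in $R$, and $L$ assigns a \emph{list} $L(B)\subseteq[n]$ to each $B\in\B$. The chart \emph{fits} $w\in W$ if $\B=\B_w(R)$ and each list $L(B)$ contains every index in $[n]$ that conflicts with $B$.

The next lemma says that once a chart with short lists is known, few polynomials are relevant. The simplices in its proof come from the bottom-vertex triangulation used by Clarkson \cite{Clarkson}.

\begin{lem}\label{lem:local}
Let $(R,\B,L)$ be a chart that fits some member of $W$, with lists of size at most $\lambda$. Let $R\subseteq R'\subseteq[n]$. There is a sequence $\mathcal P$ of $\Oh(\mu n\lambda^{D+1})$ polynomials of degree at most $D$ in the variables $w_i$, $i\in R'$, with the following property. If the chart fits $w\in W$, then the sign pattern of $\mathcal P$ at $w$ determines a chart $(R',\B',L')$ that fits $w$ and has lists of size at most $(D+1)\lambda$.
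\end{lem}

\begin{proof}
If $J$ is a subset of a member of $\B$, let $\beta(J)$ be the lexicographically first member of $\B$ that contains $J$. For each chain $\emptyset=J_0\subset J_1\subset\dots\subset J_D\in\B$ with $|J_j|=j$, call the tuple $\Delta=(\beta(J_0),\dots,\beta(J_D))$ a \emph{cell}. Let $L(\Delta):=\bigcup_jL(\beta(J_j))$. There are at most $D!\,\mu n$ cells, and $|L(\Delta)|\leq(D+1)\lambda$. None of this depends on $w$.

Suppose that the chart fits $w$. Let $\Delta_w$ be the convex hull of the points $x_{\beta(J_0)},\dots,x_{\beta(J_D)}$. We claim that the sets $\Delta_w$ cover $P_w(R)$. The non-empty faces of this simple polytope are the sets $F_J$ on which the inequalities indexed by $J$ are tight, where $J$ is a subset of a member of $\B$. If $|J|<D$, then every point of $F_J$ lies on a segment from the vertex $x_{\beta(J)}$ of $F_J$ to a point of some facet $F_{J\cup\{i\}}$ of $F_J$. The claim follows by repeating this step, starting from $J=\emptyset$. Since $P_w(R)$ is the closure of its interior, it is already covered by those $\Delta_w$ that are $D$-dimensional.

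If $i\notin L(\Delta)$, then $\ip{a_i}{x}<w_i$ at each of the $D+1$ points that define $\Delta_w$. Hence
\begin{equation}\label{eq:strict}
\ip{a_i}{x}<w_i\quad\text{for all }x\in\Delta_w\text{ and }i\notin L(\Delta).
\end{equation}
Say that a cell $\Delta$ \emph{certifies} a basis $B\subseteq L(\Delta)\cap R'$ if
\begin{enumerate}
\item[(a)] $\Delta_w$ is $D$-dimensional and contains $x_B$, and
\item[(b)] $\ip{a_i}{x_B}\leq w_i$ for all $i\in L(\Delta)\cap R'$.
\end{enumerate}
By \eqref{eq:strict}, every certified basis is in $\B_w(R')$. Conversely, let $B\in\B_w(R')$. Then $x_B\in P_w(R)$, so (a) holds for some cell $\Delta$. By \eqref{eq:strict} we have $B\subseteq L(\Delta)$, and (b) holds since $x_B\in P_w(R')$. Thus $\B_w(R')$ is exactly the set of certified bases.

By Cramer's rule, (a) is decided by the signs of $D+2$ determinants: the one with columns $(1,x_{\beta(J_j)})$ for $0\leq j\leq D$, and those obtained from it by replacing one column by $(1,x_B)$. These are polynomials of degree at most $D$. Condition (b) is decided by the signs of at most $(D+1)\lambda$ linear forms. Only variables indexed by $R'$ occur. Let $\mathcal P$ consist of these polynomials, for each of the $\Oh(\mu n\lambda^D)$ pairs $(\Delta,B)$.

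The sign pattern of $\mathcal P$ at $w$ determines $\B':=\B_w(R')$. For $B\in\B'$, let $L'(B):=L(\Delta)$, where $\Delta$ is the lexicographically first cell that certifies $B$. By \eqref{eq:strict}, this list contains every index that conflicts with $B$.
\end{proof}

\subsection{Shortening the lists}

A \emph{$K$-chart} is a chart $(R,\B,L)$ with $|R\setminus O|\leq4n/K$ whose lists have size at most $3\gamma K^4$. We now show that $K$ can be halved at a small cost.

The difficulty is that the lists involve all $n$ indices, while we can only afford sign patterns in $\Oh(n/K)$ variables. We overcome it by using the fact that the normals are fixed. The order in which a translated hyperplane $\ip{a_i}{x}=w_i$ meets the vertices of $P_w(R)$ does not depend on where that hyperplane actually lies. So for most $i$ we can guess a superset of its conflicts without looking at $w_i$.

\begin{lem}\label{lem:halve}
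Let $\max\{2,\log\mu\}\leq K\leq n$. For every $2K$-chart there is a set of at most
\begin{equation}\label{eq:cheap}
\exp\Big(\Oh\Big(\frac nK\log(\mu K)\Big)\Big)
\end{equation}
$K$-charts such that every $w\in W$ fitted by the given chart is fitted by one of them.
\end{lem}

\begin{proof}
Call a choice \emph{cheap} if the number of options is bounded as in \eqref{eq:cheap}. By \eqref{eq:binom}, choosing a subset of $[n]$ of size $\Oh(n/K)$ is cheap. By Lemma~\ref{lem:signs}, so is choosing a sign pattern of $n(\mu K)^{\Oh(1)}$ given polynomials of degree at most $D$ in $\Oh(n/K)$ variables. (Add unused variables if there are fewer than $n/K$.)

Let $(R,\B,L)$ be the given chart, and suppose that it fits $w\in W$. We specify a $K$-chart that fits $w$ by five cheap choices. The options for each choice depend only on the given chart and on the previous choices.

\medskip\noindent\emph{Choice 1: the sample.} Choose the set $S$ from Lemma~\ref{lem:net}, and let $R':=R\cup S$. Then $|R'\setminus O|\leq4n/K$. Since $K\leq n$, we have $|R'|\in\Oh(n/K)$. Every member of $\B_w(R')$ conflicts with at most $\Lambda:=\gamma K^2$ indices.

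\medskip\noindent\emph{Choice 2: the new vertices.} Choose the sign pattern at $w$ of the polynomials from Lemma~\ref{lem:local}. This gives a chart $(R',\B',L')$ that fits $w$, with lists of size at most $\lambda_0:=3\gamma(D+1)(2K)^4$. By \eqref{eq:hyp}, $|\B'|\leq\mu n$. It remains to shorten the lists.

\medskip\noindent\emph{Choice 3: the orders.} For $i\in[n]$, let $\B_i:=\{B\in\B':i\in L'(B)\}$. Call $i$ \emph{crowded} if $|\B_i|>\mu\lambda_0K$. Since $\sum_i|\B_i|\leq\mu n\lambda_0$, at most $n/K$ indices are crowded. Choose the sign pattern at $w$ of the linear forms
$$\ip{a_i}{x_B-x_{B^*}},\qquad i\text{ not crowded},\quad B,B^*\in\B_i.$$
There are at most $n(\mu\lambda_0K)^2$ of these forms, and they involve only variables indexed by $R'$. So the choice is cheap.

For each uncrowded $i$ we can now sort $\B_i$ by decreasing value of $\ip{a_i}{x_B}$, breaking ties lexicographically. The members of $\B'$ that conflict with $i$ form an initial segment of this order.

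We use these orders in a process that involves no further choice. Let $\HH_0:=\B'$. For $t=0,1,\dots$, while $\HH_t\neq\emptyset$, perform the following round. Put
$$m_t:=\big\lfloor\Lambda K^2|\HH_t|/n\big\rfloor.$$
Each uncrowded index $i$ \emph{marks} the first $m_t$ members of $\B_i\cap\HH_t$, or all of them if there are fewer. Let $\HH_{t+1}$ be the set of bases that receive more than $2\Lambda K^2$ marks in this round. For $B\in\HH_t\setminus\HH_{t+1}$, let $L_1(B)$ be the set of indices that mark $B$ in this round.

Round $t$ makes at most $nm_t\leq\Lambda K^2|\HH_t|$ marks, so $|\HH_{t+1}|\leq|\HH_t|/2$. If $m_t=0$ then $\HH_{t+1}=\emptyset$. Hence there are at most $\log(\mu\Lambda K^2)+2$ rounds, which is $\Oh(K)$ since $\log\mu\leq K$. Every $B\in\B'$ receives a set $L_1(B)$ of size at most $2\Lambda K^2$.

\medskip\noindent\emph{Choice 4: the exceptions.} Let $X$ be the set of indices that are crowded, or that conflict with more than $m_t$ members of $\HH_t$ for some round $t$. The members of $\HH_t$ have at most $\Lambda|\HH_t|$ conflicts in total. So round $t$ contributes at most
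$$\frac{\Lambda|\HH_t|}{m_t+1}\leq\frac{n}{K^2}$$
indices to $X$. Thus $|X|\in\Oh(n/K)$, and choosing $X$ is cheap.

Suppose that $i\notin X$ conflicts with $B\in\HH_t\setminus\HH_{t+1}$. The members of $\HH_t$ that conflict with $i$ form an initial segment of $\B_i\cap\HH_t$ of length at most $m_t$. Thus $i$ marks $B$ in round $t$, and $i\in L_1(B)$.

\medskip\noindent\emph{Choice 5: the conflicts of the exceptions.} Choose the sign pattern at $w$ of the linear forms
$$\ip{a_i}{x_B}-w_i,\qquad B\in\B',\quad i\in X\cap L'(B).$$
There are at most $\mu n\lambda_0$ of them, in the $\Oh(n/K)$ variables indexed by $R'\cup X$. So this choice is cheap. For each $B\in\B'$, it determines the set $L_2(B)$ of indices in $X$ that conflict with $B$. We have $|L_2(B)|\leq\Lambda$.

\medskip
The list $L''(B):=L_1(B)\cup L_2(B)$ contains every index that conflicts with $B$. Its size is at most $2\Lambda K^2+\Lambda\leq3\gamma K^4$. Hence $(R',\B',L'')$ is a $K$-chart that fits $w$.
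\end{proof}

Iterating Lemma~\ref{lem:halve} gives the goal of this section.

\begin{thm}\label{thm:types}
There is a constant $c=c(D)$ such that
$$\big|\{\B_w([n]):w\in W\}\big|\leq\big(c\,\mu\log^{4D+4}\mu\big)^n.$$
\end{thm}

\begin{proof}
For every $w\in W$, the polytope $P_w(O)$ is a simplex. So the chart with $R=O$, with all $D$-subsets of $O$ as bases, and with every list equal to $[n]$, fits every $w\in W$. It is a $K$-chart for every $K>n$.

Let $K_*$ be the least power of $2$ that is at least $\max\{2,\log\mu\}$. Apply Lemma~\ref{lem:halve} for each power of two $K$ with $K_*\leq K\leq n$, in decreasing order. (If there is no such $K$, then the initial chart is a $K_*$-chart.) We obtain a set of $K_*$-charts such that every $w\in W$ is fitted by one of them. Since $K_*\geq\log\mu$, the logarithm of the number of these charts is at most a constant times
$$n\sum_{j\geq0}\frac{\log\mu+\log K_*+j}{2^jK_*}\in\Oh(n).$$

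For each of these charts that fits some $w\in W$, apply Lemma~\ref{lem:local} with $R'=[n]$ and $\lambda=3\gamma K_*^4\in\Oh(\log^4\mu)$. Then $\B_w([n])$ is determined by the chart and a sign pattern of $\Oh(\mu n\log^{4D+4}\mu)$ polynomials of degree at most $D$ in $n$ variables. The result follows from Lemma~\ref{lem:signs}.
\end{proof}

\begin{cor}
For any $n$ vectors in $\R^D$, the simple $D$-polytopes that have these vectors as outer facet normals belong to at most $n^{(\floor{D/2}-1)n}(\log n)^{\Oh(n)}$ labelled combinatorial types.
\end{cor}

\begin{proof}
A small change of the right-hand sides preserves the type of a simple polytope, so we may take them generic. Add $D+1$ positively spanning vectors, with generic right-hand sides so large that the new inequalities are redundant. By Lemma~\ref{lem:ubt}, condition \eqref{eq:hyp} holds with $\mu\in\Oh(n^{\floor{D/2}-1})$. Apply Theorem~\ref{thm:types}.
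\end{proof}

\section{Regular Triangulations}\label{sec:regular}

This section translates Theorem~\ref{thm:types} into the language of triangulations.

\begin{thm}\label{thm:size}
For every $d\geq1$ there is a constant $c$ with the following property. Let $A$ be a set of $n$ points that affinely spans $\R^d$. If $\mu\geq2$ and every regular triangulation of $A$ has size at most $\mu n$, then
$$\reg(A)\leq\big(c\,\mu\log^{4d+8}\mu\big)^n.$$
\end{thm}

\begin{proof}
Let $A=\{p_1,\dots,p_n\}$, $D:=d+1$ and $a_i:=(1,p_i)\in\R^D$. No triangulation has more than $n^D$ simplices, so we may assume that $\mu\leq n^D$.

A vector $x\in\R^D$ encodes an affine function on $\R^d$ whose value at $p_i$ is $\ip{a_i}{x}$. A basis $B$ is a $d$-simplex, and $x_B$ is the affine function that agrees with the heights on its vertices. The lift of $B$ is a lower facet exactly when this function is at most $w_i$ at every $p_i$. Thus $T(w)=\B_w([n])$ for generic $w$.

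Add $D+1$ vectors that positively span $\R^D$, indexed by a set $O$ disjoint from $[n]$. For each regular triangulation $T$, fix generic heights that induce it. Extend them to a generic vector $w$ indexed by $[n]\cup O$, with new coordinates so large that the points $x_B$, $B\in T$, satisfy the new inequalities. Then $P_w([n]\cup O)\neq\emptyset$, and
$$T=\{B\in\B_w([n]\cup O):B\subseteq[n]\}.$$
So distinct triangulations give distinct sets $\B_w([n]\cup O)$.

We now verify \eqref{eq:hyp}. Let $O\subseteq R\subseteq[n]\cup O$. Choose generic heights $w'\in\R^n$ that agree with $w$ on $R\cap[n]$, and are so large elsewhere that $P_w(R)\subseteq P_{w'}([n])$. This is possible because $P_w(R)$ is bounded.

Let $B\in\B_w(R)$. The inequalities indexed by $B\cap[n]$ are tight on a face of $P_{w'}([n])$ that contains $x_B$. Since $A$ spans $\R^d$, this polyhedron contains no line, so the face has a vertex. Hence $B\cap[n]$ is a subset of a simplex of the regular triangulation $T(w')$. There are at most $2^D\mu n$ such subsets, and at most $2^{D+1}$ possibilities for $B\cap O$. Therefore $|\B_w(R)|\leq2^{2D+1}\mu n$.

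Theorem~\ref{thm:types}, applied to the $n+D+1$ vectors with $2^{2D+1}\mu$ in place of $\mu$, gives
$$\reg(A)\leq\big(c'\mu\log^{4d+8}\mu\big)^{n+D+1}$$
for some constant $c'$. Since $\mu\leq n^D$, the last $D+1$ factors contribute $2^{\Oh(n)}$, which is absorbed into $c$.
\end{proof}

\begin{cor}
In every fixed dimension, $n$-point sets whose regular triangulations all have size $\Oh(n)$ have $2^{\Oh(n)}$ regular triangulations.
\end{cor}

By Lemma~\ref{lem:ubt}, every point set satisfies the hypothesis of Theorem~\ref{thm:size} with $\mu\in\Oh(n^{\ceil{d/2}-1})$. Moreover $\ceil{d/2}-1=\floor{(d-1)/2}$. Together with the lower bound of Padrol, Philippe and Santos in Lemma~\ref{lem:known}, this proves our main theorem.

\begin{thm}\label{thm:main}
For every $d\geq3$,
$$n^{\floor{(d-1)/2}n}\,2^{-\Oh(n)}\leq\reg_d(n)\leq n^{\floor{(d-1)/2}n}\,(\log n)^{(4d+8)n}\,2^{\Oh(n)}.$$
In particular, $\reg_d(n)=(n!)^{\floor{(d-1)/2}+o(1)}$.
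\end{thm}

Thus suitable cyclic polytopes maximise the number of regular triangulations, up to a factor of $(\log n)^{\Oh(n)}$. In $\R^3$ and in $\R^4$ the maximum is $(n!)^{1+o(1)}$.

\section{Lattice Triangulations}\label{sec:lattice}

This section shows that regularity is not needed for the exponential bound in \eqref{eq:gkz}. There are no heights here, and hence no sign patterns. Instead we show that a large family of lattice simplices has many overlapping pairs. This takes the place of the crossing lemma in the planar argument of Ajtai et al.~\cite{ACNS}. We then count independent sets by the method of Kleitman and Winston \cite{KW}.

Let $\Vol$ be $d!$ times Lebesgue measure, so that a $d$-simplex with vertices in $\Z^d$ has positive integer volume. Let $P$ be a lattice $d$-polytope with $\Vol(P)=V$. A \emph{lattice triangulation} of $P$ is a triangulation with all its vertices in $\Z^d$. Two simplices \emph{overlap} if their interiors meet. A \emph{packing} is a set of simplices no two of which overlap.

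For each power of two $v$ with $1\leq v\leq V$, let $\Sv$ be the set of lattice $d$-simplices $\sigma\subseteq P$ with $v\leq\Vol(\sigma)<2v$. Let $r:=d(d+1)$.

\begin{lem}\label{lem:close}
There is a constant $c_0\geq1$ such that, for every $\sigma\in\Sv$ and $\eta>0$, at most $(c_0v/\eta)^r$ simplices $\tau\in\Sv$ satisfy $\Vol(\sigma\cap\tau)\geq\eta v$.
\end{lem}

\begin{proof}
We may assume that $\eta<2$, since otherwise there is no such $\tau$. Given $\tau$, let $\rho$ be a simplex of maximum volume in $\sigma\cap\tau$. The absolute value of a barycentric coordinate of a point $y$ with respect to $\rho$ is $\Vol(\rho')/\Vol(\rho)$, where $\rho'$ is obtained by replacing one vertex of $\rho$ by $y$. For $y\in\sigma\cap\tau$ these values are at most $1$. Hence $\eta v\leq\Vol(\sigma\cap\tau)\leq2^dd!\Vol(\rho)$.

Now let $y$ be a vertex of $\tau$. Then $\rho'\subseteq\tau$, so the coordinates of $y$ with respect to $\rho$ have absolute value at most $2v/\Vol(\rho)\leq2^{d+1}d!/\eta$. Since $\rho\subseteq\sigma$, the barycentric coordinates of $y$ with respect to $\sigma$ have absolute value at most $2^{d+1}(d+1)!/\eta$. By Cramer's rule they are integer multiples of $1/\Vol(\sigma)$. So each of them takes at most $c_0v/\eta$ values. The simplex $\tau$ is determined by $d$ such coordinates for each of its $d+1$ vertices.
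\end{proof}

Let $\varepsilon:=1/(4r)$. For a given $v$, let $Z:=V/v$. Note that a packing in $\Sv$ has at most $Z$ members.

\begin{lem}\label{lem:overlap}
Let $\F\subseteq\Sv$ have $sZ$ members, where $s\geq(8c_0v)^{2r}$. Then some $\sigma\in\F$ overlaps at least $s^{1+2\varepsilon}$ members of $\F$, counting itself.
\end{lem}

\begin{proof}
Apply the Cauchy--Schwarz inequality to the sum of the indicator functions of the members of $\F$. This gives
$$\sum_{\sigma,\tau\in\F}\Vol(\sigma\cap\tau)\geq\frac{(|\F|v)^2}{V}=|\F|\,vs.$$
So some $\sigma\in\F$ satisfies $\sum_{\tau\in\F}\Vol(\sigma\cap\tau)\geq vs$.

Let $\eta:=c_0v(4/s)^{1/r}$. By Lemma~\ref{lem:close}, at most $s/4$ terms of this sum are at least $\eta v$, and they contribute at most $vs/2$. The other terms are less than $\eta v$, and they contribute at least $vs/2$. Thus the number of positive terms is at least
$$\frac{s}{2\eta}\geq\frac{s^{1+1/r}}{8c_0v}\geq s^{1+2\varepsilon}.\qedhere$$
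\end{proof}

\begin{thm}\label{thm:lattice}
Every lattice $d$-polytope of normalised volume $V$ has at most $2^{\Oh(V)}$ lattice triangulations.
\end{thm}

\begin{proof}
We first count the packings in $\Sv$ for a fixed $v$. Let $s_0:=(c_1v)^{2r}$, where the constant $c_1\geq8c_0$ is so large that $\exp(-s^\varepsilon)\leq\frac12s^{-1-\varepsilon}$ for all $s\geq c_1$. Define
$$\alpha(t):=\min\{1,(t/Z)^{-1-\varepsilon}\},\qquad f(M):=(\e s_0)^Z\exp\Big(\sum_{t=1}^M\alpha(t)\Big).$$
We prove by induction on $M$ that every family $\F\subseteq\Sv$ with $M$ members contains at most $f(M)$ packings.

If $M\leq s_0Z$, then by \eqref{eq:binom} there are at most $(\e s_0)^Z$ subsets of $\F$ of size at most $Z$, as required.

Otherwise let $s:=M/Z>s_0$, so that $\alpha(M)=s^{-1-\varepsilon}$. By Lemma~\ref{lem:overlap}, some $\sigma\in\F$ overlaps exactly $g$ members of $\F$, where $g\geq s^{1+2\varepsilon}$. At most $f(M-1)$ packings avoid $\sigma$, and at most $f(M-g)$ contain it. Since $\alpha$ is non-increasing,
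$$\frac{f(M-1)+f(M-g)}{f(M)}\leq\e^{-\alpha(M)}+\e^{-g\alpha(M)}\leq\Big(1-\frac{\alpha(M)}2\Big)+\exp(-s^\varepsilon)\leq1.$$
This completes the induction.

Now $\sum_{t\geq1}\alpha(t)\leq\int_0^\infty\alpha(t)\,dt=(1+1/\varepsilon)Z$. So the logarithm of the number of packings in $\Sv$ is $\Oh((V/v)\log(2v))$. A lattice triangulation is the union of one packing from each class $\Sv$. Summing over $v=2^j$, the logarithm of the number of lattice triangulations is at most a constant times $V\sum_{j\geq0}(j+1)2^{-j}=4V$.
\end{proof}

\begin{cor}
Let $P$ be a fixed lattice $d$-polytope. As $m\to\infty$, the dilate $mP$ has $2^{\Theta(m^d)}$ lattice triangulations, where the constants depend on $P$.
\end{cor}

\begin{proof}
The upper bound is Theorem~\ref{thm:lattice}. For the lower bound, $mP$ has $\Theta(m^d)$ interior lattice points. Every subset of them is the set of interior vertices of some triangulation: triangulate $mP$ using only its vertices, and insert the chosen points by stellar subdivisions.
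\end{proof}

\section{Open Problems}\label{sec:open}

The following questions are left open by our methods.

\begin{itemize}
\item The bounds in Theorem~\ref{thm:main} differ by a factor of $(\log n)^{\Oh(n)}$. Is $\reg_d(n)\leq n^{\floor{(d-1)/2}n}\,2^{\Oh(n)}$? More generally, can the factor $\log^{4d+8}\mu$ be removed from Theorem~\ref{thm:size}? It arises because Lemma~\ref{lem:halve} becomes too expensive once $K$ is much smaller than $\log\mu$.

\item Theorem~\ref{thm:size} assumes that \emph{every} regular triangulation of $A$ is small. Does an arbitrary set of $n$ points in $\R^d$ have at most $2^{\Oh(n)}$ regular triangulations of size $\Oh(n)$?

\item Suppose that every triangulation of an $n$-point set in $\R^3$, regular or not, has size $\Oh(n)$. Must the number of triangulations be $2^{\Oh(n)}$? Theorem~\ref{thm:lattice} gives a positive answer for the lattice points of a cube.

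\item The constant in Theorem~\ref{thm:lattice} is large. What is the exponential growth rate of the number of unimodular triangulations of $[0,m]^3$, and is it strictly greater than the rate for the regular ones?
\end{itemize}

\end{document}
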